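\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\law}{law}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Parallel repetition of $k$-player projection games]{Parallel repetition of $k$-player projection games, at a uniform rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a $k$-player projection game of value $1-\eps$, repeated $n$ times in parallel, has value at most $\exp(-\eps^2n/(72k^2))$, whatever its size and question distribution. We also treat games of small value and few repetitions. For each fixed $k$, all three bounds are optimal up to constants.
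\end{abstract}

\maketitle

\section{Main result}\label{main_result}

Let $k\ge2$. A \emph{$k$-player projection game} $G$ consists of a finite probability space $(\mathcal Q,\mu)$ and maps between finite sets
\[
x^j:\mathcal Q\to\mathcal X^j,
\qquad
\sigma^j_q:\mathcal A^j\to\mathcal C,
\qquad
j=1,\ldots,k,\quad q\in\mathcal Q.
\]
A referee draws $q\sim\mu$ and sends the question $x^j(q)$ to player $j$. Without communicating, each player returns an answer $a^j\in\mathcal A^j$. The players win if their answers project to the same label:
\[
\sigma_q^1(a^1)=\cdots=\sigma_q^k(a^k).
\]
The largest possible winning probability is denoted by $\val(G)$. Shared and private randomness do not increase it. To exclude trivial cases, we assume that $\mu$ has full support and that $\val(G)>0$.
\smallskip

In the product $G_1\otimes\cdots\otimes G_n$, the referee draws $q_1,\ldots,q_n$ independently, each player receives all of their $n$ questions at once, and all $n$ games must be won. This is again a projection game.
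\smallskip

A \emph{model} of $G$ is a tuple $(Q,\Omega,A^1,\ldots,A^k)$ of finitely-valued random variables, with $Q\in\mathcal Q$ and $A^j\in\mathcal A^j$, such that almost surely
\[
\sigma_Q^1(A^1)=\cdots=\sigma_Q^k(A^k)=:C.
\]
The law of $Q$ may differ from $\mu$. With $X^j=x^j(Q)$, the \emph{cost} of the model is
\[
D(Q\,\|\,\mu)+\sum_{j=1}^k I(Q;\Omega,A^j\mid X^j)+(k-1)\,H(C\mid Q,\Omega).
\]
Here $D$, $I$ and $H$ are relative entropy, mutual information and entropy, in natural logarithms. A random variable inside $D$ stands for its law. Let $K(G)$ be the infimum of the cost over all models of $G$.

\begin{theorem}\label{main}
Let $G_1,\ldots,G_n$ be $k$-player projection games, and let $K=\sum_iK(G_i)$. Then
\[
\exp\bigl(-K-4\sqrt K\bigr)
\le
\val(G_1\otimes\cdots\otimes G_n)
\le
\exp\Bigl(-\frac{K}{4k^2}\Bigr).
\]
\end{theorem}

Thus $K(G)$, which involves a single copy of $G$, determines the exponential decay rate of $\val(G^{\otimes n})$ within a factor $4k^2$.
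\smallskip

The cost can be eliminated from the upper bound. Put $L=\log(1/\val(G))$. The lower bound with $n=1$ reads $L\le K(G)+4\sqrt{K(G)}$, so that
\begin{equation}\label{K_L}
K(G)\ge\frac{L^2}{(\sqrt{L+4}+2)^2}\ge\frac{L^2}{2L+16}\ge\frac{\min\{L,L^2\}}{18}.
\end{equation}
Since $L\ge1-\val(G)$, we obtain, for every $n$,
\begin{align}
\val(G^{\otimes n})&\le\exp\Bigl(-\frac{\eps^2n}{72k^2}\Bigr)
&&\text{if }\val(G)=1-\eps,\label{high}\\
\val(G^{\otimes n})&\le\val(G)^{n/(72k^2)}
&&\text{if }\val(G)\le1/e.\label{low}
\end{align}

When $\eps^2n$ is small, the loss is at least of order $\eps\sqrt n$, which is more than \eqref{high} gives. From now on, the symbols $\lesssim$ and $\gtrsim$ hide absolute constants only.

\begin{theorem}\label{few}
Let $G_1,\ldots,G_n$ be $k$-player projection games with $\val(G_i)=1-\eps_i$. Then
\[
1-\val(G_1\otimes\cdots\otimes G_n)
\gtrsim
\min\Bigl\{1,\ \frac1{k^2}\Bigl(\sum_{i=1}^n\eps_i^2\Bigr)^{1/2}\Bigr\}.
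\]
\end{theorem}

For fixed $k$, only the constants in these bounds can be improved. For \eqref{low}, this follows from $\val(G^{\otimes n})\ge\val(G)^n$. For \eqref{high} and Theorem~\ref{few}, it follows from a variant of Raz's odd cycle example~\cite{Raz11}.

\begin{theorem}\label{sharp}
Let $k,m\ge2$ be integers, and let $\eps=1/(2m)$. There is a $k$-player projection game $G$ with one-bit answers and $\val(G)=1-\eps$ such that
\[
1-\val(G^{\otimes n})\lesssim\eps\sqrt n\quad\text{for all }n,
\qquad
\liminf_{n\to\infty}\val(G^{\otimes n})^{1/n}\ge\exp\Bigl(-\frac{4\pi^2\eps^2}{k}\Bigr).
\]
\end{theorem}

In particular, a power of $k$ is necessary in \eqref{high}. The best power lies between $1$ and $2$, and we do not determine it.
\smallskip

For two players, exponential decay is Raz's theorem~\cite{Raz98}; see also Holenstein~\cite{Hol}. Rao~\cite{Rao} proved the bound $\exp(-c\eps^2n)$, with an absolute $c>0$, for two-player projection games. Dinur and Steurer~\cite{DS} added the cases of small value and of few repetitions. In \cite{Rao,DS}, one of the two maps $\sigma^j_q$ is injective. The Hellinger value of Barak et al.~\cite{BHHRRS} and the relaxation $\val_+$ of \cite{DS} are two-player predecessors of $K(G)$.
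\smallskip

Dinur and Steurer list tight bounds for more than two players as an open problem. The theorems above solve it for projection games with any fixed number of players.
\smallskip

The closest earlier result is due to Bhangale, Braverman, Khot, Liu, and Minzer~\cite{BBKLM}, whose definition of a $k$-player projection game we use. They proved exponential decay at a rate that depends on the size of the game. Their reduction halves the exponent at each step, and the number of steps depends on the game. They also observed that the problem is not a direct consequence of the two-player case, since any $k-1$ of the players may be able to agree perfectly.
\smallskip

For general multiplayer games, Verbitsky~\cite{Ver} proved that the value tends to zero. Exponential decay was obtained for anchored games~\cite{BVY} and expanding games~\cite{DHVY}, and XOR games were treated in~\cite{BM}. Exponential decay has recently been established for all games; see the exposition~\cite{Exp}, which uses the Hales--Jewett theorem. The rate there again depends on the game, whereas the rates in \eqref{high} and \eqref{low} depend only on $k$ and $\val(G)$.
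\smallskip

The proof follows the information-theoretic scheme of \cite{Raz98,Hol}, except that we condition on winning all coordinates, as Tyagi and Watanabe~\cite{TW} do for nonsignalling strategies. For $k\ge3$ this scheme meets a known obstacle~\cite{BVY,DHVY}. To make the players independent, one reveals $k-1$ questions per coordinate, while correlated sampling calls for revealing only one. We reveal only one and give up independence. Each player is then blind to one block of the remaining randomness, and Han's inequality forces the common label to have small entropy. This extends the observation behind Rao's theorem. A nearly deterministic label can be reproduced by players who sample their answers independently.
\smallskip

The two halves of Theorem~\ref{main} occupy \S\,\ref{upper} and \S\,\ref{lower}. Theorems~\ref{few} and~\ref{sharp} are derived in \S\,\ref{proof_few} and \S\,\ref{proof_sharp}.

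\section{The upper bound}\label{upper}

For a vector $Y$, let $Y_{-j}$ be the vector with the $j$-th entry deleted, and let $Y_B$ be its restriction to a set $B$ of indices. We begin with an entropy form of the Loomis--Whitney inequality.

\begin{lemma}\label{LW}
Let $\lambda=\lambda_1\otimes\cdots\otimes\lambda_k$ be a product probability measure on a finite set, and let $Y=(Y_1,\ldots,Y_k)$ be any random element of its support. Suppose that, for every $j$, the random variable $Z$ is almost surely a function of $Y_{-j}$. Then
\[
H(Z)\le(k-1)\,D(Y\,\|\,\lambda).
\]
\end{lemma}

\begin{proof}
By the chain rule, $D(Y\,\|\,\lambda)=\sum_le_l$, where
\[
e_l=\E\,D\bigl(\law(Y_l\mid Y_1,\ldots,Y_{l-1})\,\|\,\lambda_l\bigr).
\]
By convexity, removing $Y_j$ from the conditioning does not increase $e_l$. Hence $D(Y_{-j}\,\|\,\lambda_{-j})\le\sum_{l\ne j}e_l$. Summing over $j$ gives Han's inequality~\cite{Han}:
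\[
\sum_{j=1}^kD(Y_{-j}\,\|\,\lambda_{-j})\le(k-1)\,D(Y\,\|\,\lambda).
\]
Apply it to $\law(Y\mid Z)$ and average over $Z$. By the assumption on $Z$,
\begin{align*}
\E\,D\bigl(\law(Y\mid Z)\,\|\,\lambda\bigr)&=D(Y\,\|\,\lambda)+H(Z),\\
\E\,D\bigl(\law(Y_{-j}\mid Z)\,\|\,\lambda_{-j}\bigr)&=D(Y_{-j}\,\|\,\lambda_{-j})+H(Z)\ge H(Z).
\end{align*}
Therefore $kH(Z)\le(k-1)\bigl(D(Y\,\|\,\lambda)+H(Z)\bigr)$.
\end{proof}

Fix an optimal deterministic strategy for $G_1\otimes\cdots\otimes G_n$. Let $\mu=\mu_1\otimes\cdots\otimes\mu_n$, and let $W$ be the set of $(q_1,\ldots,q_n)$ on which the strategy wins. Put
\[
\gamma=\mu(W),
\qquad
r=\log\frac1\gamma,
\qquad
\nu=\mu(\,\cdot\mid W).
\]
Let $Q=(Q_1,\ldots,Q_n)\sim\nu$. Write $X_i^j$ and $A_i^j$ for the question and the answer of player $j$ in coordinate $i$, and $C_i$ for the common label there. Each $A_i^j$ is a function of $X^j=(X_1^j,\ldots,X_n^j)$.
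\smallskip

We have $D(\nu\,\|\,\mu)=r$. By the chain rule, every function $U$ of $Q$ satisfies
\begin{equation}\label{budget}
\E\,D\bigl(\nu(\,\cdot\mid U)\,\|\,\mu(\,\cdot\mid U)\bigr)\le r.
\end{equation}
Relative entropy with respect to a product measure is superadditive over the coordinates. In particular,
\begin{equation}\label{marginals}
\sum_{i=1}^nD(Q_i\,\|\,\mu_i)\le r.
\end{equation}

Let $T_1,\ldots,T_n$ be independent of each other and of $Q$, with
\[
\P(T_l=0)=\frac12,
\qquad
\P(T_l=j)=\frac1{2k},\quad j=1,\ldots,k.
\]
They split the coordinates into blocks $B_j=\{l:T_l=j\}$, $0\le j\le k$. In coordinate $l$ we reveal
\[
R_l=
\begin{cases}
(0,Q_l),&T_l=0,\\
(j,X_l^j),&T_l=j\ge1.
\end{cases}
\]
Finally, put
\[
Z_i=(C_l:l\in B_0,\ l<i),
\qquad
\Omega_i=(R_{-i},Z_i).
\]
Then $(Q_i,\Omega_i,A_i^1,\ldots,A_i^k)$ is a model of $G_i$. Note that $\Omega_i$ determines $T_{-i}$, and that $(Q,\Omega_i)$ is independent of $T_i$.

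\begin{lemma}\label{labels}
The labels satisfy
\[
\sum_{i=1}^nH(C_i\mid Q_i,\Omega_i)\le2(k-1)\,r.
\]
\end{lemma}

\begin{proof}
Fix $T=t$ and a value of $R$. Under $\mu(\,\cdot\mid R)$, the vector $Q_{B_0}$ is constant and the vectors $Q_{B_1},\ldots,Q_{B_k}$ are independent.
\smallskip

Let $1\le j\le k$. The questions of player $j$ in $B_0\cup B_j$ are fixed by $R$. Hence $X^j$ is a function of the vectors $Q_{B_{j'}}$ with $j'\notin\{0,j\}$. Under $\nu$, the same is true of $C_{B_0}$, because $C_l=\sigma^j_{Q_l}(A_l^j)$. Apply Lemma~\ref{LW} with $\lambda=\mu(\,\cdot\mid R)$, and average over $R$ using \eqref{budget}. This gives
\[
H(C_{B_0}\mid R,\,T=t)\le(k-1)\,r.
\]
By the chain rule, the left side equals
\[
\sum_{i:\,t_i=0}H(C_i\mid Q_i,\Omega_i,\,T=t).
\]
The $i$-th entropy depends on $t$ only through $t_{-i}$, and its average is $H(C_i\mid Q_i,\Omega_i)$. It remains to average over $t$, using $\P(T_i=0)=1/2$.
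\end{proof}

Next, put
\[
d_i^j=\E\,D\bigl(\law(Q_i\mid X_i^j,\Omega_i,A_i^j)\,\|\,\mu_i(\,\cdot\mid X_i^j)\bigr).
\]
Then
\begin{equation}\label{I_d}
I(Q_i;\Omega_i,A_i^j\mid X_i^j)\le d_i^j,
\end{equation}
since the difference is $\E\,D\bigl(\law(Q_i\mid X_i^j)\,\|\,\mu_i(\,\cdot\mid X_i^j)\bigr)$.

\begin{lemma}\label{leak}
For every player $j$,
\[
\sum_{i=1}^nd_i^j\le2k\,r.
\]
\end{lemma}

\begin{proof}
Fix $T=t$, and let $U$ consist of $X^j$ and all $Q_l$ with $l\notin B_j$. Under $\mu(\,\cdot\mid U)$, the variables $Q_i$, $i\in B_j$, are independent with laws $\mu_i(\,\cdot\mid X_i^j)$. By \eqref{budget} and superadditivity,
\[
\sum_{i:\,t_i=j}\E\,D\bigl(\law(Q_i\mid U)\,\|\,\mu_i(\,\cdot\mid X_i^j)\bigr)\le r.
\]
The variable $U$ determines $R$ and all answers of player $j$. It therefore determines $C_l=\sigma^j_{Q_l}(A_l^j)$ for $l\in B_0$, and hence the triple $(X_i^j,\Omega_i,A_i^j)$. By convexity, the inequality stays true when $U$ is replaced by this triple in the $i$-th term. The new $i$-th term depends on $t$ only through $t_{-i}$, and its average is $d_i^j$. Now average over $t$, using $\P(T_i=j)=1/(2k)$.
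\end{proof}

By \eqref{I_d},
\[
K(G_i)\le\kappa_i:=D(Q_i\,\|\,\mu_i)+\sum_{j=1}^kd_i^j+(k-1)\,H(C_i\mid Q_i,\Omega_i).
\]
Combining \eqref{marginals} with Lemmas~\ref{labels} and~\ref{leak},
\begin{equation}\label{total}
\sum_{i=1}^n\kappa_i\le\bigl(1+2k^2+2(k-1)^2\bigr)\,r\le4k^2r.
\end{equation}
Thus $r\ge K/(4k^2)$, which is the upper bound in Theorem~\ref{main}. \qed

\section{The lower bound}\label{lower}

We turn a model into a strategy in two steps. The players first try to agree on a value $\omega$ of $\Omega$, and then choose their answers privately. For two players, related arguments appear in \cite{Hol,BHHRRS,DS,BG}. The first step is correlated sampling~\cite{KT,Hol}.

\begin{lemma}\label{sampling}
Let $\mathcal O$ be a finite set, and suppose that player $j$ knows a function $p_j:\mathcal O\to[0,1]$. There is a protocol, using shared randomness and no communication, in which each player selects an element of $\mathcal O$ and
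\[
\P(\text{all players select }\omega)\ge\frac{\min_jp_j(\omega)}{\sum_{\omega'}\max_jp_j(\omega')}
\]
for every $\omega$, provided that the denominator is positive.
\end{lemma}

\begin{proof}
The players share a sequence of independent uniform points $(\omega,\theta)$ in $\mathcal O\times[0,1]$. Player $j$ selects $\omega$ from the first point with $\theta<p_j(\omega)$, and selects arbitrarily if $p_j=0$. The first point below the graph of $\max_jp_j$ is uniform in that region. If it also lies below the graph of $\min_jp_j$, all players select it.
\end{proof}

For the second step, fix a model $(Q,\Omega,A^1,\ldots,A^k)$ of a game $G$. If player $j$ has the question $x$ and has selected $\omega$, they privately draw an answer from
\[
\law(A^j\mid X^j=x,\ \Omega=\omega).
\]
If the condition has probability zero, they give a fixed answer. Let $s(q,\omega)$ be the probability of winning when the referee has drawn $q$ and all players have selected $\omega$.

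\begin{lemma}\label{answers}
For every model,
\[
\E\log\frac1{s(Q,\Omega)}\le\sum_{j=1}^kI(Q;A^j\mid X^j,\Omega)+(k-1)\,H(C\mid Q,\Omega).
\]
\end{lemma}

\begin{proof}
Fix $(q,\omega)$ in the support of $(Q,\Omega)$. Let $\xi$ be the law of $C$ given $(Q,\Omega)=(q,\omega)$, and let $\xi_j$ be the law of the label produced by player $j$. Then $s(q,\omega)=\sum_c\prod_j\xi_j(c)$. By Jensen's inequality,
\[
\log\frac1{s(q,\omega)}
\le
\sum_c\xi(c)\log\frac{\xi(c)}{\prod_j\xi_j(c)}
=
\sum_{j=1}^kD(\xi\,\|\,\xi_j)+(k-1)\,H(\xi).
\]
The measures $\xi$ and $\xi_j$ are the images under $\sigma_q^j$ of
\[
\law(A^j\mid Q=q,\ \Omega=\omega)
\quad\text{and}\quad
\law(A^j\mid X^j=x^j(q),\ \Omega=\omega).
\]
By data processing, the average of $D(\xi\,\|\,\xi_j)$ over $(q,\omega)$ is at most $I(Q;A^j\mid X^j,\Omega)$.
\end{proof}

\begin{theorem}\label{rounding}
If $G$ has a model of cost $\kappa$, then
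\[
\log\frac1{\val(G)}\le\kappa+4\sqrt\kappa.
\]
\end{theorem}

\begin{proof}
For $q$ in the support of $Q$, put
\[
p(\omega\mid q)=\P(\Omega=\omega\mid Q=q),
\qquad
p_j(\omega\mid q)=\P(\Omega=\omega\mid X^j=x^j(q)),
\]
and
\[
S(q)=\sum_\omega\max_jp_j(\omega\mid q),
\qquad
\ell_j=\log\frac{p(\Omega\mid Q)}{p_j(\Omega\mid Q)}.
\]
Player $j$ knows $p_j(\,\cdot\mid q)$; on a question outside the support of $X^j$, they use the zero function. By Lemma~\ref{sampling},
\[
\val(G)\ge\sum_{q,\omega}\mu(q)\,\frac{\min_jp_j(\omega\mid q)}{S(q)}\,s(q,\omega),
\]
where the sum is over the support of $(Q,\Omega)$. Jensen's inequality with respect to the law of $(Q,\Omega)$ gives
\begin{equation}\label{four_terms}
\log\frac1{\val(G)}
\le
D(Q\,\|\,\mu)+\E\max_j\ell_j+\E\log S(Q)+\E\log\frac1{s(Q,\Omega)}.
\end{equation}
We bound the two middle terms by means of
\[
I_0:=\sum_{j=1}^k\E\,\ell_j=\sum_{j=1}^kI(Q;\Omega\mid X^j)\le\kappa.
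\]

Let $\varphi(u)=e^{-u}-1+u\ge0$. For $u\ge0$, comparing derivatives shows that $(1-e^{-u})^2\le2\varphi(u)$. Hence $u\le\varphi(u)+\sqrt{2\varphi(u)}$ for all real $u$, and
\[
\max_j\ell_j\le\Phi+\sqrt{2\Phi},
\qquad
\Phi=\sum_j\varphi(\ell_j).
\]
Since $\E e^{-\ell_j}\le1$, we have $\E\Phi\le I_0$. Therefore
\begin{equation}\label{max_term}
\E\max_j\ell_j\le I_0+\sqrt{2I_0}.
\end{equation}

Next, any two probability vectors satisfy the standard inequality
\begin{equation}\label{hellinger}
\sum\bigl(\sqrt P-\sqrt{P'}\bigr)^2\le D(P\,\|\,P').
\end{equation}
It shows that $\E h(Q)\le I_0$, where
\[
h(q)=\sum_j\sum_\omega\Bigl(\sqrt{p_j(\omega\mid q)}-\sqrt{p(\omega\mid q)}\Bigr)^2.
\]
Since $\max_j\sqrt{p_j}\le\sqrt p+\max_j|\sqrt{p_j}-\sqrt p|$, the Euclidean triangle inequality gives $\sqrt{S(q)}\le1+\sqrt{h(q)}$. Thus
\begin{equation}\label{S_term}
\E\log S(Q)\le2\,\E\sqrt{h(Q)}\le2\sqrt{I_0}.
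\end{equation}

Insert \eqref{max_term}, \eqref{S_term} and Lemma~\ref{answers} into \eqref{four_terms}. By the chain rule for mutual information, the terms without a square root add up to $\kappa$. The others add up to $(2+\sqrt2)\sqrt{I_0}\le4\sqrt\kappa$.
\end{proof}

Independent models of $G_1,\ldots,G_n$ together form a model of $G_1\otimes\cdots\otimes G_n$, and their costs add. Theorem~\ref{rounding} now yields the lower bound in Theorem~\ref{main}. \qed

\section{Proof of Theorem~\ref{few}}\label{proof_few}

We return to the notation of \S\,\ref{upper}, and put
\[
\delta=1-\gamma,
\qquad
\|\eps\|=\Bigl(\sum_i\eps_i^2\Bigr)^{1/2}.
\]
If $\|\eps\|\ge k$, then \eqref{K_L} and Theorem~\ref{main} give $\gamma\le e^{-1/72}$. If $\|\eps\|\le k$ and $\delta\ge1/(12k)$, then $\delta\ge\|\eps\|/(12k^2)$. So we may assume that
\[
\delta\le\frac1{12k},
\]
and it suffices to prove $\|\eps\|\lesssim k^2\delta$. In this range, $r\le2\delta$.
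\smallskip

As in \cite{DS}, the gain comes from sampling weights that are mostly close to $0$ or $1$. Fix $i$, and let $\beta$ be the law of $R_{-i}$ when $Q$ is drawn from $\mu$ instead of $\nu$. For $q\in\mathcal Q_i$ and $\omega=(\rho,z)$ with $\beta(\rho)>0$, put
\[
w(q,\omega)=\frac{\gamma\,\P(Q_i=q,\ \Omega_i=\omega)}{\mu_i(q)\,\beta(\rho)}.
\]
This is the probability under $\mu$, given $Q_i=q$ and $R_{-i}=\rho$, that the players win all coordinates and $Z_i=z$. In particular,
\begin{equation}\label{mass}
\sum_\omega\beta(\rho)\,w(q,\omega)=1-\delta_i(q),
\qquad
\delta_i(q):=\mu(W^c\mid Q_i=q).
\end{equation}
The function $\delta_i$ has mean $\delta$ under $\mu_i$. Let $v_i$ be its variance. The functions $\delta_i-\delta$, $1\le i\le n$, are projections of $\mathbf 1_{W^c}$ onto mutually orthogonal subspaces of $L^2(\mu)$. Hence
\begin{equation}\label{bessel}
\sum_{i=1}^nv_i\le\delta.
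\end{equation}

\begin{lemma}\label{boolean}
For every $q\in\mathcal Q_i$,
\[
\sum_\omega\beta(\rho)\,w(q,\omega)\log\frac1{w(q,\omega)}\le k\,\delta_i(q).
\]
\end{lemma}

\begin{proof}
Fix $\rho$, and let $g=\sum_zw(q,(\rho,z))$. Suppose that $g>0$, and condition on $Q_i=q$ and $R_{-i}=\rho$. The conditioned measure $\mu$ is a product over the blocks $B_j\setminus\{i\}$, $1\le j\le k$, and the conditioned measure $\nu$ has relative entropy $\log(1/g)$ with respect to it. As in Lemma~\ref{labels}, any $k-1$ of these blocks determine $Z_i$ under $\nu$. By Lemma~\ref{LW},
\[
\sum_z\frac wg\log\frac gw\le(k-1)\log\frac1g.
\]
Consequently,
\[
\sum_zw\log\frac1w\le kg\log\frac1g\le k(1-g).
\]
This also holds when $g=0$. Average over $\rho\sim\beta$ and use \eqref{mass}.
\end{proof}

For a function $f(q,\omega)$, write
\[
\int f=\sum_{q,\omega}\mu_i(q)\,\beta(\rho)\,f(q,\omega).
\]
Let $w_j(q,\omega)$ be the average of $w(q',\omega)$ over $q'\sim\mu_i(\,\cdot\mid x^j(q))$. It depends on $q$ only through the question of player $j$. The law of $(Q_i,\Omega_i)$ is $\mu_i\beta w/\gamma$. If $Q_i$ is redrawn from $\mu_i(\,\cdot\mid X_i^j)$, this law becomes $\mu_i\beta w_j/\gamma$. By convexity, the relative entropy of the first law with respect to the second is at most $d_i^j$. So \eqref{hellinger} gives
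\begin{equation}\label{Delta}
\int\Delta^2\le\sum_jd_i^j\le\kappa_i,
\qquad
\Delta:=\max_j\bigl|\sqrt{w_j}-\sqrt w\bigr|.
\end{equation}

Let $\psi:[0,1]\to[0,1]$ equal $0$ on $[0,1/2]$, equal $1$ on $[3/4,1]$, and be linear in between. Put
\[
M=\max_j\psi(\sqrt{w_j}),
\qquad
N=\min_j\psi(\sqrt{w_j}),
\qquad
F=8\Delta\mathbf 1_E+64\Delta^2,
\]
where $E=\{3/8\le\sqrt w\le7/8\}$. Any two of the numbers $M$, $N$ and $\psi(\sqrt w)$ differ by at most $F$. On $E$, this holds because $\psi$ is $4$-Lipschitz. Outside $E$, the three numbers coincide unless $\Delta\ge1/8$, and then $F\ge1$.
\smallskip

On $E$ we have $w\log(1/w)\gtrsim1$, so Lemma~\ref{boolean} gives $\int\mathbf 1_E\lesssim k\delta$. By \eqref{Delta} and Cauchy--Schwarz,
\begin{equation}\label{F}
\int F\lesssim\sqrt{k\delta\kappa_i}+\kappa_i.
\end{equation}

We now play $G_i$. The players select $\omega$ by Lemma~\ref{sampling} with $p_j=\beta\,\psi(\sqrt{w_j})$. They then answer as in Lemma~\ref{answers}, using the model $(Q_i,\Omega_i,A_i^1,\ldots,A_i^k)$. Given $q$, they lose with probability at most
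\begin{equation}\label{ratio}
\frac{\sum_\omega\beta\,(M-Ns)}{\sum_\omega\beta M},
\end{equation}
whenever the denominator is positive.
\smallskip

Consider the numerator. Since $\psi(\sqrt w)\le4w$,
\[
M-Ns=(M-N)+N(1-s)\le2F+4w(1-s).
\]
By Lemma~\ref{answers} and \eqref{I_d},
\[
\int w(1-s)=\gamma\,\E\bigl[1-s(Q_i,\Omega_i)\bigr]\le\E\log\frac1{s(Q_i,\Omega_i)}\le\kappa_i.
\]
Thus the numerator has mean at most $2\int F+4\kappa_i$ under $\mu_i$.
\smallskip

For the denominator, we use $\psi(\sqrt w)\ge w-2w\log(1/w)$. Indeed, the left side is $1$ for $w\ge9/16$, and the right side is nonpositive for $w\le9/16$. By \eqref{mass} and Lemma~\ref{boolean},
\[
\sum_\omega\beta M\ge1-3k\,\delta_i(q)-\sum_\omega\beta F.
\]
This is at least $1/4$ unless $\delta_i(q)>1/(6k)$ or $\sum_\omega\beta F>1/4$. By the inequalities of Chebyshev and Markov, these two events have $\mu_i$-probability at most $144k^2v_i$ and $4\int F$, respectively.
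\smallskip

Averaging \eqref{ratio} over the remaining $q$ and using \eqref{F}, we get
\[
\eps_i\lesssim\sqrt{k\delta\kappa_i}+\kappa_i+k^2v_i.
\]
By \eqref{total}, $\sum_i\kappa_i\le8k^2\delta$. Together with \eqref{bessel}, this gives
\[
\|\eps\|
\lesssim
\Bigl(k\delta\sum_i\kappa_i\Bigr)^{1/2}+\sum_i\kappa_i+k^2\sum_iv_i
\lesssim
k^2\delta,
\]
as required. \qed

\section{Proof of Theorem~\ref{sharp}}\label{proof_sharp}

The referee draws $q=(u,b,J)$ uniformly from
\[
\{0,\ldots,m-1\}\times\{0,1\}\times\{1,\ldots,k\}.
\]
All players are told $J$. Player $J$ receives the position $(u+b)\bmod m$, and the others receive $u$. Each answers with a bit. The map $\sigma_q^j$ flips the bit if $j=J$, $u=m-1$ and $b=1$, and is the identity otherwise.
\smallskip

Fix $J$, and let $f$ and $f'$ be the answer functions of player $J$ and of any other player. Winning for all $(u,b)$ would require
\[
f(0)=f'(0)=f(1)=\cdots=f(m-1)=f'(m-1)\ne f(0).
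\]
So at least one of the $2m$ pairs $(u,b)$ is lost. Always answering $0$ loses exactly one, whence $\val(G)=1-\eps$.
\smallskip

We define a model by Raz's strategy~\cite{Raz11}, with the sine profile of Kindler et al.~\cite{KORW}. Let $Q\sim\mu$. Given $Q=(u,b,J)$, let $\Omega$ have the law
\[
P_u(\omega)=\frac2m\sin^2\frac{\pi(\omega-u)}m,
\qquad
\omega=0,\ldots,m-1.
\]
A player with position $y$ answers $\mathbf 1\{y>\Omega\}$. These answers win whenever $\Omega\ne u$, hence almost surely. Moreover, $A^j$ is a function of $(X^j,\Omega)$. So $s(Q,\Omega)=1$, and the cost is $\sum_jI(Q;\Omega\mid X^j)$.
\smallskip

If $J\ne j$, player $j$ knows $u$. If $J=j$, then $u$ is uniform on two adjacent positions given $X^j$. By rotational symmetry, $I(Q;\Omega\mid X^j)=\eta/k$, where
\[
\eta=\frac12D(P_0\,\|\,\bar P)+\frac12D(P_1\,\|\,\bar P),
\qquad
\bar P=\frac{P_0+P_1}2.
\]
Bounding relative entropy by the $\chi^2$-divergence,
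\[
\eta
\le
\sum_\omega\frac{(P_0-P_1)^2}{2(P_0+P_1)}
\le
\sum_\omega\bigl(\sqrt{P_0}-\sqrt{P_1}\bigr)^2
=
4\sin^2\frac\pi{2m}
\le
4\pi^2\eps^2.
\]
Thus $K(G)\le\eta$, and Theorem~\ref{main} gives
\[
1-\val(G^{\otimes n})\le\min\bigl\{1,\ n\eta+4\sqrt{n\eta}\bigr\}\lesssim\eps\sqrt n.
\]

For the second assertion, apply \eqref{four_terms} to $n$ independent copies of the model. The first and last terms vanish, and $S\le k$. Each $\ell_j$ is a sum of $n$ independent copies of a bounded random variable with mean $\eta/k$. Consequently, for fixed $k$ and $m$,
\[
\log\frac1{\val(G^{\otimes n})}
\le
\log k+\frac{n\eta}k+\sum_{j=1}^k\E\,|\ell_j-\E\ell_j|
\le
\frac{4\pi^2\eps^2n}k+O(\sqrt n).
\]
Dividing by $n$ and letting $n\to\infty$ completes the proof. \qed

\end{document}
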